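\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bfk}{\mathbf{k}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\SA}{\mathscr{A}}
\newcommand{\SI}{\mathscr{I}}
\newcommand{\SK}{\mathscr{K}}
\newcommand{\SN}{\mathscr{N}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\into}{\hookrightarrow}
\newcommand{\lHom}{\mathscr{H}\!\mathit{om}}
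\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ob}{ob}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem*{conventions*}{Conventions}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\title{Local complete intersection curves and Murphy's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every singularity type of finite type over $\BZ$ occurs on the moduli stack of projective local complete intersection curves. Structures of multiplicity $20$ on smooth curves in smooth threefolds already suffice. In particular, in every positive characteristic there are local complete intersection curves that do not lift to characteristic $0$. Embedding dimension $3$ is optimal: a curve with planar singularities always lifts, whether it is reduced or not.
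\end{abstract}

\maketitle

{\hypersetup{linkcolor=black}\tableofcontents}

\subsection*{Key words} Multiple curves, local complete intersections, deformation theory, Murphy's law, lifting to characteristic zero.

\subsection*{2020 MSC} 14D15, 14H10, 14M10.

\section{Introduction}

This paper concerns the two classical sources of unobstructedness in deformation theory: being a \emph{curve}, and being a \emph{local complete intersection} (lci). By a curve we mean a proper scheme of pure dimension $1$ over a field, possibly nonreduced. An lci curve $Y$ has no local obstructions and no coherent cohomology in degree $2$, so all its obstructions lie in $\HH^1(Y,\mathscr T^1_Y)$. If $Y$ is reduced, the sheaf $\mathscr T^1_Y$ has finite support and this group vanishes. Then $Y$ has a smooth deformation space, and lifts to characteristic $0$. We determine what remains of these statements for arbitrary lci curves.

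Following Vakil \cite{Vakil}, a \emph{singularity type} is a class of pointed schemes of finite type over $\BZ$, for the equivalence relation generated by pointed smooth morphisms. An algebraic stack satisfies \emph{Murphy's law} if every singularity type occurs on a smooth chart of it. Families of curves form an algebraic stack, locally of finite type over $\BZ$ \cite[Moduli of Curves]{Stacks}. We denote by $\CL_e$ the open substack of lci curves of embedding dimension at most $e$ at every geometric point.

\smallbreak
Our main result, which combines Theorems \ref{thm:murphy} and \ref{thm:planar} below, reads as follows.

\begin{thm}\label{thm:A}
Fix an integer $e\geq 1$. The stack $\CL_e$ satisfies Murphy's law if and only if $e\geq 3$. For every prime $p$, there is an lci curve over $\overline{\BF}_p$ of embedding dimension at most $e$ that does not lift to characteristic $0$ if and only if $e\geq 3$.
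\end{thm}

We obtain the pathologies by transferring the whole deformation theory of a surface to an abstract curve.

\begin{thm}\label{thm:B}
Let $S$ be a smooth connected projective surface over an algebraically closed field, with $\omega_S$ ample and $\HH^1(S,\OO_S)=0$. There is an irreducible projective lci curve $Y$, contained in a smooth threefold and of multiplicity $20$ along the smooth curve $Y_{\mathrm{red}}$, such that the versal deformation rings of $Y$ and $S$ become isomorphic after adjoining formal variables. In positive characteristic this holds for deformations over the Witt vectors.
\end{thm}

The curve $Y$ is explicit. We embed $S$ in the space $\BP^7$ of linear functionals $\varphi$ on binary forms of degree $7$. Away from codimension $2$, such a functional defines a complete intersection algebra
\[
\varphi\quad\mapsto\quad \bfk[x,y]/\mathrm{Ann}(\varphi)
\]
of length $20$. A general curve $C\subset S$ of large degree misses the bad locus, so these algebras form a finite flat cover of $C$. We obtain $Y$ by twisting $x$ and $y$ by a very positive line bundle. The twist prevents $Y$ from splitting up, and reduces its deformations to the graded ones. Serre vanishing then shows that a graded deformation of $Y$ remembers the embedding $C\into\BP^7$, and with it the surface.

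\smallbreak
Liftability of smooth curves is due to Grothendieck \cite[Exp.~III]{SGA1}; see \cite{DM} for stable curves and \cite[Moduli of Curves]{Stacks} for reduced lci curves. Serre \cite{Serre} gave the first nonliftable smooth projective variety. Vakil \cite{Vakil} established Murphy's law for deformations of smooth surfaces, and for smooth curves equipped with a projective embedding or a linear series. In the latter examples the abstract curve is unobstructed. Jelisiejew \cite{Jelisiejew} constructed nonliftable finite schemes. Their products with $\BP^1$ are nonliftable Cohen--Macaulay curves, but there the obstruction is local, which cannot happen for an lci scheme. To our knowledge, no nonliftable lci curve was known. Since finite lci schemes are unobstructed, $1$ is the least dimension in which an lci scheme can have a singular deformation space.

\smallbreak
Two ideas in the proof have a history. Recovering an embedded surface from a curve of large degree on it goes back to Fantechi and Pardini \cite{FP}, and was used in \cite{Vakil}. Proposition \ref{prop:lefschetz} extends their argument to curves mapping to $\BP^7$ only up to a twist by a $\mathrm{PGL}_2$-bundle. The use of weights to compare graded and ungraded deformations is modelled on the work of Pinkham \cite{Pinkham} and Jelisiejew \cite{Jelisiejew}.

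\begin{conventions*}
The field $\bfk$ is algebraically closed, of characteristic $p\geq 0$. We set $\Lambda=\bfk$ if $p=0$ and $\Lambda=W(\bfk)$ if $p>0$. Deformation functors are defined on the category $\Art_\Lambda$ of local artinian $\Lambda$-algebras with residue field $\bfk$. A \emph{small extension} is a surjection $B\onto A$ in $\Art_\Lambda$ whose kernel is killed by $\fm_B$. The cotangent space of a local $\Lambda$-algebra $R$ is $\fm_R/(\fm_R^2+\fm_\Lambda R)$. All our functors satisfy Schlessinger's conditions (H1)--(H3), and thus have hulls \cite{Schlessinger}. If $\mathsf D\to\mathsf D'$ is smooth, the hull of $\mathsf D$ is a power series ring over the hull of $\mathsf D'$.
\end{conventions*}

\section{Binary septics and multiple curves}

In this section we attach a multiple curve to a family of functionals on binary septics, and we identify its graded deformations (Lemma \ref{lemma:graded}). We then put a surface in general position in $\BP^7$ (Lemma \ref{lemma:position}).

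\subsection{Apolarity in families}
We use a relative version of Macaulay's inverse systems; see \cite{IK} for the classical theory.

\begin{definition}
A \emph{septic} on a scheme $C$ is a pair $(V,\varphi)$, where $V$ is a rank $2$ vector bundle and $\varphi\colon\Sym^7V\onto L$ is a surjection onto a line bundle. For $0\leq i\leq 7$, multiplication followed by $\varphi$ gives a map
\[
c_i\colon \Sym^iV\to\lHom(\Sym^{7-i}V,L).
\]
The septic is \emph{nondegenerate} if $c_3$ is injective on every fibre.
\end{definition}

Let $(V,\varphi)$ be nondegenerate. On a fibre, a nonzero element of $\ker c_i$ with $i\leq 3$ would have a nonzero multiple in $\ker c_3$. So $c_i$ is the inclusion of a subbundle for $i\leq 3$, and by transposition it is surjective for $i\geq 4$. Consider the graded ideal
\[
\SI=\bigoplus_{i\leq 7}\ker c_i\oplus\bigoplus_{i\geq 8}\Sym^iV\subset\Sym V
\]
and set
\begin{equation}\label{eqn:Y}
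\SA=\Sym V/\SI,\qquad Y(V,\varphi)=\Spec_C\SA\subset\Spec_C\Sym V.
\end{equation}
The graded pieces $\SA_0,\ldots,\SA_7$ are vector bundles of ranks $1,2,3,4,4,3,2,1$, and their formation commutes with base change. We have $\SA_i=\Sym^iV$ for $i\leq 3$ and $\SA_7=L$, and the multiplication pairings $\SA_i\otimes\SA_{7-i}\to\SA_7$ are perfect.

The fibres of $\SA$ are therefore artinian Gorenstein quotients of a polynomial ring in two variables, hence complete intersections \cite[Cor.~21.20]{Eisenbud}. Thus $Y(V,\varphi)\to C$ is a finite flat lci morphism of degree $20$. If $C$ is a smooth connected projective curve over $\bfk$, then $Y=Y(V,\varphi)$ is an irreducible projective lci curve in the smooth threefold $\Spec_C\Sym V$. It has multiplicity $20$ along $Y_{\mathrm{red}}=C$.

In this situation, let $\Def_{(C,V,\varphi)}$ be the functor of deformations of $C$ together with the septic; the line bundle $L$ deforms as well. Let $\Def_Y^{\gr}$ be the functor of deformations of the sheaf of \emph{graded} algebras $\OO_Y=\SA$, the base ring being placed in degree $0$.

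\begin{lemma}\label{lemma:graded}
The construction \eqref{eqn:Y} defines an isomorphism $\Def_{(C,V,\varphi)}\cong\Def_Y^{\gr}$.
\end{lemma}

\begin{proof}
Nondegeneracy is a condition on fibres, so the map is defined. We construct its inverse. Let $\SA_A$ be a graded deformation over $A\in\Art_\Lambda$. Its degree $0$ part is the structure sheaf of a deformation $C_A$ of $C$. Each piece $\SA_{A,i}$ is $A$-flat with locally free reduction, so it is a vector bundle on $C_A$. Set $V_A=\SA_{A,1}$. By Nakayama's lemma the map $\Sym V_A\to\SA_A$ is surjective, and in degree $7$ it gives a septic $\varphi_A$. The pairings $\SA_{A,i}\otimes\SA_{A,7-i}\to\SA_{A,7}$ are perfect, because their reductions are. So the kernel of $\Sym^iV_A\onto\SA_{A,i}$ is $\ker c_i$ for all $i\leq 7$, and $\SA_A$ is the algebra attached to $(V_A,\varphi_A)$.
\end{proof}

\subsection{Surfaces in general position}
Let $E$ be the free $\Lambda$-module with basis $x,y$. From now on $\BP^7_\Lambda$ is the space of line bundle quotients of $\Sym^7E$, and $\BP^7$ is its closed fibre. Thus a $\bfk$-point of $\BP^7$ is a nonzero functional $\varphi$ on $\bfk[x,y]_7$, up to scale. A form $F$ of degree $i$ is \emph{apolar} to $\varphi$ if $\varphi$ vanishes on $F\cdot\bfk[x,y]_{7-i}$.

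Set $\fg=\mathfrak{gl}_2(\bfk)/\bfk\cdot\id$. The action of $\GL_2$ on $\BP^7$ induces a map $\fg\otimes\OO_{\BP^7}\to T_{\BP^7}$. We need to avoid two closed subsets of $\BP^7$:
\begin{itemize}
\item the set $Z$ of those $\varphi$ that admit either a nonzero apolar cubic, or a nonzero apolar quartic $F$ with $\partial F=0$ for some nonzero $\partial\in\bfk\partial_x+\bfk\partial_y$;
\item the set $Z'$ of those $\varphi$ for which $\fg\to T_\varphi\BP^7$ is not injective.
\end{itemize}

\begin{lemma}\label{lemma:dimensions}
In every characteristic we have $\dim Z\leq 5$ and $\dim Z'\leq 4$.
\end{lemma}

\begin{proof}
The functionals to which a given cubic is apolar form a $\BP^2$, and cubics vary in a $\BP^3$. The functionals to which a given quartic is apolar form a $\BP^3$. For the first bound it is therefore enough to see that the quartics killed by some $\partial\neq 0$ form a subset of dimension at most $2$ in $\BP^4$. The kernel of $\partial_x$ is spanned by the monomials $x^iy^{4-i}$ with $i=0$ in $\bfk$. If $p\neq 2$ it has dimension at most $2$, and $\partial$ varies in a $\BP^1$. If $p=2$ it is the $3$-dimensional space of squares, which is independent of $\partial$. The bound follows in both cases.

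A point of $Z'$ is an eigenvector, in the dual of $\bfk[x,y]_7$, of a nonscalar element $\xi\in\mathfrak{gl}_2$. Up to conjugation, rescaling and adding scalars, $\xi$ is $x\partial_x$ or $y\partial_x$. If $p\neq 2$, the eigenspaces of these two operators on $\bfk[x,y]_7$ have dimension at most $3$, and so do those of their transposes. Since $\xi$ varies in $\BP(\fg)=\BP^2$, we get $\dim Z'\leq 2+2$. If $p=2$, multiplication gives an isomorphism of $\mathfrak{gl}_2$-modules
\[
\bfk[x,y]_7\cong\langle x,y\rangle\otimes\langle x^6,x^4y^2,x^2y^4,y^6\rangle,
\]
with trivial action on the second factor. The eigenspaces of a nonscalar $2\times 2$ matrix are lines, so $Z'$ lies in the Segre variety $\BP^1\times\BP^3$.
\end{proof}

\begin{lemma}\label{lemma:position}
Let $S\subset\BP^7$ be a smooth projective surface. After translating $S$ by a general element of $\GL_8$, the set $S\cap Z$ is finite, and the map $\fg\otimes\OO_S\to N=N_{S/\BP^7}$ fits in an exact sequence of vector bundles
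\begin{equation}\label{eqn:Q}
0\to\fg\otimes\OO_S\xrightarrow{\ a\ }N\to Q\to 0.
\end{equation}
\end{lemma}

\begin{proof}
We use the dimension statement in Kleiman's theorem \cite[Thm.~2\,(i)]{Kleiman}, which is valid in all characteristics: in a homogeneous space, a general translate of a subvariety meets a given subvariety properly. The first claim then follows from Lemma \ref{lemma:dimensions}.

The Grassmann bundle $\mathrm{Gr}(2,T_{\BP^7})$ has dimension $17$ and is homogeneous under $\GL_8$. Let $\Sigma$ be the closed set of pairs $(\varphi,\Pi)$ in it such that $\fg\to T_\varphi\BP^7/\Pi$ is not injective. The part of $\Sigma$ over $Z'$ has dimension at most $4+10$. Over any other point, $\Pi$ has to meet a fixed $3$-dimensional subspace nontrivially, so it moves in a family of dimension $2+5$. Thus $\dim\Sigma\leq 14$. The tangent planes of $S$ form a surface in $\mathrm{Gr}(2,T_{\BP^7})$, and a general translate of it misses $\Sigma$. This says that $a$ is injective on every fibre.
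\end{proof}

\section{Deformations of multiple curves and of surfaces}

This section is devoted to the proof of Theorem \ref{thm:B}. We compare $\Def_Y^{\gr}$ first with the functor $\Def_Y$ of all deformations of $Y$, and then with $\Def_S$.

\subsection{Comparing graded and ungraded deformations}
Let $Y$ be a proper lci $\bfk$-scheme whose structure sheaf is a sheaf of graded $\bfk$-algebras. The tangent and obstruction spaces of $\Def_Y$ inherit gradings
\[
T^i=\Ext^i(\BL_{Y/\bfk},\OO_Y)=\bigoplus_{d\in\BZ}T^i_d,\qquad i=1,2.
\]
Our convention is that a class in $T^1_d$ perturbs an equation of degree $j$ by a function of degree $j+d$.

We recall the graded form of obstruction theory \cite[III.2 and IV.2]{Illusie}. Let $B\onto A$ be a small extension of graded rings in $\Art_\Lambda$, with $\Lambda$ in degree $0$, and let $I$ be its kernel. Let $Y_A$ be a deformation of $Y$ whose structure sheaf is a graded $A$-algebra. Then the usual obstruction to lifting $Y_A$ to $B$ lies in the degree $0$ part $(T^2\otimes I)_0$. If it vanishes, $Y_A$ has a \emph{graded} lifting. In that case the graded liftings form a torsor under $(T^1\otimes I)_0$, compatibly with the action of $T^1\otimes I$ on all liftings.

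\begin{prop}\label{prop:weights}
Assume that $T^1_d=0$ for $d<0$ and that $T^2_d=0$ for $d>0$. Then the hull of $\Def_Y$ is a power series ring over the hull of $\Def_Y^{\gr}$.
\end{prop}

\begin{proof}
Let $R$ and $R_0$ be the hulls of $\Def_Y$ and $\Def_Y^{\gr}$. The tangent space of $R_0$ is $T^1_0$. Choose a homogeneous basis $e_1,\ldots,e_n$ of $\bigoplus_{d>0}T^1_d$, and set
\[
R_1=R_0[[s_1,\ldots,s_n]],\qquad \deg s_j=-\deg e_j<0.
\]
For $\nu\geq 1$ consider the graded rings $A_\nu=R_1/\fm_{R_1}^\nu$ and $A_\nu^0=A_\nu/(s)=R_0/\fm_{R_0}^\nu$. Let $Y_\nu^0$ be the versal graded deformation over $A_\nu^0$.

We first extend the $Y_\nu^0$ to compatible graded deformations $Y_\nu$ over $A_\nu$. To define $Y_2$, pull $Y_2^0$ back along $A_2^0\into A_2$ and act by $\sum e_j\otimes s_j$. Given $Y_\nu$ with $\nu\geq 2$, glue it to $Y_{\nu+1}^0$ along $Y_\nu^0$. This gives a graded deformation over the target of the small extension
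\[
A_{\nu+1}\onto A_\nu\times_{A_\nu^0}A_{\nu+1}^0.
\]
The kernel $I$ of this extension is contained in $(s)$, so it lies in negative degrees. Hence $(T^2\otimes I)_0=0$, and a graded lifting $Y_{\nu+1}$ exists.

The formal deformation $(Y_\nu)$ is induced by a homomorphism $\rho\colon R\to R_1$. As $T^1$ has no part of negative degree, $\rho$ is an isomorphism on cotangent spaces. It is therefore surjective, and we have to show that it is injective.

Suppose that it is not. Then $\rho$ factors through a quotient $R'$ of $R$ such that $J=\ker(R'\onto R_1)$ has length $1$. Lift the $s_j$ to $R'$. They form a regular sequence in $R_1=R'/J$, so $(s)\cap J=(s)J=0$. Hence $R_0'=R'/(s)$ is an extension
\[
0\to J\to R_0'\to R_0\to 0,
\]
and $R_0'\to R_0$ is an isomorphism on cotangent spaces. Choose $\nu$ such that $J\cap\fm_{R_0'}^\nu=0$ and set $B=R_0'/\fm_{R_0'}^\nu$, so that $R_0'=R_0\times_{A_\nu^0}B$. Since $B$ is a quotient of $R$, the deformation $Y_\nu^0$ lifts to $B$. Its obstruction vanishes, so it also has a graded lifting, with $B$ placed in degree $0$. By versality of $R_0$, the projection $R_0\onto A_\nu^0$ lifts to $B$. This yields a section of $R_0'\to R_0$. The section is an isomorphism on cotangent spaces, hence surjective. This forces $J=0$, a contradiction.
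\end{proof}

\subsection{Twisting by a positive line bundle}
Let $C\subset\BP^7$ be a smooth connected projective curve disjoint from $Z$. For a line bundle $M$ on $C$, the tautological quotient on $\BP^7$ gives a nondegenerate septic
\begin{equation}\label{eqn:twist}
V=E\otimes M,\qquad\varphi\colon\Sym^7E\otimes M^7\onto\OO_C(1)\otimes M^7.
\end{equation}

\begin{lemma}\label{lemma:twist}
If $\deg M\gg 0$, the curve $Y=Y(V,\varphi)$ satisfies $T^1_d=0$ for $d<0$ and $T^2_d=0$ for $d>0$.
\end{lemma}

\begin{proof}
The normal module $\SN=\lHom_{\SA}(\SI/\SI^2,\SA)$ is locally free over $\SA$, and its formation commutes with restriction to the fibres of $Y\to C$. The dual of $\BL_{Y/C}$ is the complex $V^\vee\otimes\SA\to\SN$, in degrees $0$ and $1$. Its part of weight $d$ is a complex of vector bundles on $C$, which is zero for all but finitely many $d$. Denote this part, in the case $M=\OO_C$, by
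\[
\SK_d=\bigl[\SK_d^0\to\SK_d^1\bigr].
\]
The twist by $M$ tensors the degree $i$ parts of $\SA$ and $\SI$ with $M^i$. So for general $M$ the part of weight $d$ is $\SK_d\otimes M^d$. The transitivity triangle of $Y\to C\to\Spec\bfk$ gives exact sequences
\[
\BH^i(C,\SK_d\otimes M^d)\to T^i_d\to\HH^i(C,T_C\otimes\SA_d).
\]
The last group vanishes if $i=2$, and also if $d<0$.

For $d>0$, the group $\BH^2(C,\SK_d\otimes M^d)$ is a quotient of $\HH^1(C,\SK_d^1\otimes M^d)$, which is zero for $\deg M\gg 0$.

For $d<0$, we claim that $\SK_d^0\to\SK_d^1$ is injective on every fibre. If $d\leq -2$ then $\SK_d^0=0$. If $d=-1$, an element of a fibre of $\SK_{-1}^0$ is a constant derivation $\partial$. Its image sends the apolar quartic $F$ to the class of $\partial F$ in the fibre of $\SA_3$, which is all of $\bfk[x,y]_3$. For $\partial\neq 0$ this class is nonzero, because $C\cap Z=\emptyset$. The claim follows. So the cokernel $\mathscr C_d$ is a vector bundle, and
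\[
\BH^1(C,\SK_d\otimes M^d)=\HH^0(C,\mathscr C_d\otimes M^d)=0
\]
for $\deg M\gg 0$.
\end{proof}

\subsection{Recovering the surface}
Let $S$ be as in Theorem \ref{thm:B}. Choose $m$ such that $\omega_S^m$ is very ample and $\HH^1(S,\omega_S^m)=0$. A smooth surface can be projected isomorphically to $\BP^5$, so there is an embedding $S\subset\BP^7$ with $\OO_S(1)=\omega_S^m$. We translate it so that the conclusions of Lemma \ref{lemma:position} hold.

By Serre vanishing and Serre duality, for $n\gg 0$ we have
\begin{equation}\label{eqn:vanishing}
\HH^1(S,\omega_S^n)=\HH^1(S,N\otimes\omega_S^{-n})=\HH^1(S,Q\otimes\omega_S^{-n})=0.
\end{equation}
Here it is essential that $Q$ is locally free. Fix such an $n$, with $\omega_S^n$ very ample. By Bertini's theorem there is a smooth connected curve $C\in|\omega_S^n|$ missing the finite set $S\cap Z$. Finally, fix $M$ as in Lemma \ref{lemma:twist}, and let $(V,\varphi)$ be the septic \eqref{eqn:twist}.

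\begin{lemma}\label{lemma:cohomology}
The following statements hold.
\begin{enumerate}
\item The map $\HH^0(S,N)\to\HH^0(C,N|_C)$ is surjective.
\item The map $\HH^1(S,N)\to\HH^1(C,Q|_C)$ is injective.
\item The map $a\colon\fg\otimes\HH^1(C,\OO_C)\to\HH^1(C,N|_C)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from \eqref{eqn:vanishing}. The same vanishings show that restriction $\HH^i(S,Q)\to\HH^i(C,Q|_C)$ is surjective for $i=0$ and injective for $i=1$. Since $\HH^1(S,\OO_S)=0$, the sequence \eqref{eqn:Q} shows that $\HH^i(S,N)\to\HH^i(S,Q)$ is also surjective for $i=0$ and injective for $i=1$. The case $i=1$ gives (2). The case $i=0$ shows that $\HH^0(C,N|_C)\to\HH^0(C,Q|_C)$ is surjective. This gives (3), because \eqref{eqn:Q} remains exact on $C$.
\end{proof}

Let $\Fl$ be the functor sending $A\in\Art_\Lambda$ to the set of isomorphism classes of data
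\[
(C_A\subset S_A\subset\BP^7_A,\ M_A),
\]
where $C_A$ and $S_A$ are embedded deformations of $C$ and $S$, and $M_A$ is a deformation of $M$ on $C_A$. There are two natural transformations
\begin{equation}\label{eqn:roof}
\Def_S\xleftarrow{\ \pi\ }\Fl\xrightarrow{\ \psi\ }\Def_{(C,V,\varphi)}.
\end{equation}
The first retains only the abstract scheme $S_A$. The second applies the construction \eqref{eqn:twist} to $C_A\subset\BP^7_A$ and $M_A$.

\begin{lemma}\label{lemma:pi}
The map $\pi$ is smooth.
\end{lemma}

\begin{proof}
Fix a small extension $B\onto A$, an element of $\Fl(A)$ and an abstract lifting $S_B$ of $S_A$. Since $\HH^1(S,\OO_S)=0$, a line bundle on $S_A$ is determined by its restriction to $S$. So $\OO_{S_A}(1)\cong\omega_{S_A/A}^m$ and $\OO_{S_A}(C_A)\cong\omega_{S_A/A}^n$. By our choice of $m$ and $n$, the sections defining $S_A\into\BP^7_A$ and $C_A$ lift to sections of $\omega_{S_B/B}^m$ and $\omega_{S_B/B}^n$. These define a lifting $C_B\subset S_B\subset\BP^7_B$. The line bundle $M_A$ lifts to $C_B$ because $\HH^2(C,\OO_C)=0$.
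\end{proof}

The next statement is the heart of the argument. In a deformation of $(C,V,\varphi)$, the ruled surface $\BP(V)$ could a priori become nontrivial. There would then be no map to $\BP^7$ at all.

\begin{prop}\label{prop:lefschetz}
The map $\psi$ is smooth.
\end{prop}

\begin{proof}
Fix a small extension $B\onto A$ with kernel $I$, an element $(C_A\subset S_A\subset\BP^7_A,M_A)$ of $\Fl(A)$, and a lifting $(C_B,V_B,\varphi_B)$ of its image under $\psi$. We must find a compatible element of $\Fl(B)$.

Choose a lifting $M_B$ of $M_A$ to $C_B$. Then $V_B\otimes M_B^{-1}$ is a lifting of the trivial bundle $E\otimes\OO_{C_A}$. It differs from the trivial lifting by a class
\[
v\in\mathfrak{gl}_2\otimes\HH^1(C,\OO_C)\otimes I.
\]
Let $\overline v$ be the image of $v$ in $\fg\otimes\HH^1(C,\OO_C)\otimes I$. Let $\ob\in\HH^1(S,N)\otimes I$ be the obstruction to lifting $S_A$ inside $\BP^7_B$, as in \cite[Thm.~6.2]{Hartshorne}. We claim that
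\begin{equation}\label{eqn:key}
\ob|_C=\pm\,a(\overline v)\quad\text{in }\HH^1(C,N|_C)\otimes I.
\end{equation}

To see this, cover $\BP^7$ by affine open sets $U_\alpha$ over which $S_A$ has embedded liftings, with ideals $J_\alpha$. The class $\ob$ is represented by the cocycle
\[
\sigma_{\alpha\beta}\colon g\mapsto(g_\alpha-g_\beta)|_S\in\OO_S\otimes I.
\]
Here $g$ is a local equation of $S$, and $g_\alpha\in J_\alpha$ and $g_\beta\in J_\beta$ are liftings of $g$ that agree over $A$. On the affine set $C\cap U_\alpha$, the given trivialisation over $A$ lifts to a trivialisation of $V_B\otimes M_B^{-1}$. The transition functions are $1+v_{\alpha\beta}$, where $(v_{\alpha\beta})$ represents $v$. In these trivialisations $\varphi_B$ defines morphisms $f_\alpha\colon C_B|_{C\cap U_\alpha}\to\BP^7_B$ that lift the inclusion of $C_A$. The difference $\delta_{\alpha\beta}=f_\alpha^\ast-f_\beta^\ast$ is a section of $T_{\BP^7}|_C\otimes I$. Up to a sign fixed by conventions, it is the vector field by which $v_{\alpha\beta}$ acts. Since $C_A\subset S_A$, the rule $\tau_\alpha(g)=f_\alpha^\ast g_\alpha$ defines a section of $N|_C\otimes I$ over $C\cap U_\alpha$. We have
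\[
\tau_\alpha(g)-\tau_\beta(g)
=f_\alpha^\ast(g_\alpha-g_\beta)+(f_\alpha^\ast-f_\beta^\ast)g_\beta
=\sigma_{\alpha\beta}(g)|_C+\delta_{\alpha\beta}(g),
\]
which proves \eqref{eqn:key}.

By \eqref{eqn:key}, the class $\ob$ maps to zero in $\HH^1(C,Q|_C)\otimes I$. So $\ob=0$ by Lemma \ref{lemma:cohomology}\,(2), and then $\overline v=0$ by Lemma \ref{lemma:cohomology}\,(3). Thus $v$ lies in $\id\otimes\HH^1(C,\OO_C)\otimes I$, and after changing the lifting $M_B$ we may assume $v=0$. Now $V_B\cong E\otimes M_B$, compatibly with the identification over $A$. Hence $\varphi_B$ defines a global morphism $f\colon C_B\to\BP^7_B$ lifting the inclusion of $C_A$. It is a closed immersion by Nakayama's lemma.

As $\ob=0$, there is a lifting $S_B\subset\BP^7_B$ of $S_A$. Pulling its equations back along $f$ gives a section $\tau\in\HH^0(C,N|_C)\otimes I$, which vanishes exactly when $f(C_B)\subset S_B$. The liftings $S_B$ form a torsor under $\HH^0(S,N)\otimes I$, and acting by a section changes $\tau$ by the restriction of that section to $C$. By Lemma \ref{lemma:cohomology}\,(1) we can arrange that $\tau=0$. Then $(f(C_B)\subset S_B\subset\BP^7_B,M_B)$ is the required element of $\Fl(B)$.
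\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $Y=Y(V,\varphi)$, with the choices made in this subsection. Its geometric properties were checked after \eqref{eqn:Y}. By Lemma \ref{lemma:twist} and Proposition \ref{prop:weights}, the hull of $\Def_Y$ is a power series ring over the hull $R_0$ of $\Def_Y^{\gr}$. By Lemma \ref{lemma:graded}, $R_0$ is also the hull of $\Def_{(C,V,\varphi)}$. Both maps in \eqref{eqn:roof} are smooth, so the hull of $\Fl$ is a power series ring over $R_0$, and also over the hull of $\Def_S$.
\end{proof}

\section{Murphy's law and lifting to characteristic zero}

We now deduce Theorem \ref{thm:A}, treating separately the cases $e\geq 3$ and $e\leq 2$.

\subsection{Embedding dimension at least 3}
The input for Theorem \ref{thm:B} is provided by the following result.

\begin{theorem}[{Vakil \cite[Thm.~1.1 and Thm.~4.4]{Vakil}}]\label{thm:vakil}
The moduli stack over $\BZ$ of smooth connected projective surfaces $S$ with $\omega_S$ very ample and $\HH^1(S,\OO_S)=0$ satisfies Murphy's law.
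\end{theorem}

\begin{theorem}\label{thm:murphy}
The stack $\CL_e$ satisfies Murphy's law for every $e\geq 3$. The singularity type of any closed point of a scheme of finite type over $\BZ$ occurs at a curve as in Theorem \ref{thm:B}.
\end{theorem}

\begin{proof}
Since $\CL_3$ is open in $\CL_e$, we may assume $e=3$. Let $X$ be of finite type over $\BZ$, and let $x_0\in X$ be a closed point, of residue characteristic $p$. By Theorem \ref{thm:vakil} there is a scheme $X'$ that is smooth over both $X$ and the stack of surfaces, and has a point over $x_0$. Choose a closed point $x'$ over $x_0$. It defines a surface $S$ over $\bfk=\overline{\BF}_p$. Let $Y$ be the curve given by Theorem \ref{thm:B}, and let $u$ be a $\bfk$-point over $[Y]$ of a smooth chart $U\to\CL_3$ of finite type.

After multiplying $X'$ and $U$ by suitable affine spaces, the completed strict henselisations at $x'$ and $u$ are isomorphic over $W(\bfk)$. By Artin approximation \cite[Cor.~2.6]{Artin}, two pointed schemes of finite type over an excellent discrete valuation ring have a common \'etale neighbourhood as soon as their complete local rings are isomorphic over the base. We apply this over the strict henselisation of $\BZ_{(p)}$. As this ring is a filtered colimit of \'etale $\BZ$-algebras, we find that $(X',x')$ and $(U,u)$ have a common \'etale neighbourhood. So the type of $(X,x_0)$ occurs at $[Y]$.

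An arbitrary point $x\in X$ specialises to a closed point $x_0$. Generisations lift along smooth morphisms, so the type of $(X,x)$ occurs on $U$ as well.
\end{proof}

\begin{corollary}\label{cor:nonliftable}
Fix a prime $p$ and an integer $r\geq 1$. There is an lci curve $Y$ over $\overline{\BF}_p$, of embedding dimension $3$ and with smooth connected reduction, with the following properties. It lifts to $W_r(\overline{\BF}_p)$, and $p^r=0$ in every noetherian local ring over which a base field extension of $Y$ lifts.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:murphy} to $\Spec\BZ/p^r$. Then an open neighbourhood of $[Y]$ in $\CL_3$, and hence in the stack of all curves, is smooth over $\BZ/p^r$.
\end{proof}

\begin{remark}
The dualising sheaf of $Y(V,\varphi)$ is the pullback of $\omega_C\otimes L^{-1}$, where $L=\OO_C(1)\otimes M^7$. Since $\deg M$ can be taken arbitrarily large, the curves in Theorem \ref{thm:B} can be chosen with $\omega_Y^{-1}$ ample.
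\end{remark}

\subsection{The planar case}
In embedding dimension $2$, the generic transversal structure of a curve is $\bfk[t]/t^a$, which has no moduli. We can therefore lift the curve with all its multiplicities preserved. The argument uses the gluing description of multiple curves that is familiar from ribbons \cite{BE} and primitive multiple curves \cite{Drezet}.

\begin{theorem}\label{thm:planar}
Assume $p>0$. Every lci curve $Y$ over $\bfk$ of embedding dimension at most $2$ is the closed fibre of a flat projective $W(\bfk)$-scheme. In particular, $\CL_1$ and $\CL_2$ do not satisfy Murphy's law.
\end{theorem}

\begin{proof}
We first lift a neighbourhood of a finite set $\Phi\subset Y$ of closed points. As $Y$ is projective, $\Phi$ lies in an affine open set $U$, which we embed in some $\BA^n$ with $n\geq 2$. By the Chinese remainder theorem, the ideal of $U$ contains $n-2$ elements whose differentials are independent at every point of $\Phi$. After shrinking around $\Phi$, they cut out a smooth affine surface in which $U$ is a Cartier divisor. Shrinking further, we may write its equation as $\prod h_j^{a_j}$, where the $h_j$ define the components of $U_{\mathrm{red}}$. Lift the surface to a smooth affine formal scheme over $W=W(\bfk)$, and lift each $h_j$ to a function $\widetilde h_j$. The equation $\prod\widetilde h_j^{a_j}=0$ defines a flat formal lifting of $U$.

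Apply this to a set $\Phi$ that meets every component of $Y$ and contains the singular points of $Y_{\mathrm{red}}$. We get a dense affine open set $U_1$ with a lifting $\mathfrak U_1$. Apply it again to the finite set $Y\setminus U_1$, to get an affine open set $U_2$ with smooth reduction, and a lifting $\mathfrak U_2$. We claim that the two liftings are isomorphic over $U_1\cap U_2$.

Let $\Spec D$ be a connected component of this affine scheme. It is irreducible, say of multiplicity $a$. Let $D_1$ and $D_2$ be the two liftings of $D$, which are flat $p$-adically complete $W$-algebras. By construction, $D_i$ contains an element $t_i$ such that $t_i^a=0$ and $D_i/t_i$ is formally smooth over $W$. The image $\overline t_i$ of $t_i$ generates the nilradical of $D$, and $(\overline t_i^{\,j})/(\overline t_i^{\,j+1})$ is free of rank $1$ over $D_{\mathrm{red}}$ for $0\leq j<a$.

Set $\Gamma=D_1/t_1$. Formal smoothness gives a section $\Gamma\to D_1$. The resulting map $\Gamma[t]/t^a\to D_1$, with $t\mapsto t_1$, is an isomorphism modulo $p$, hence an isomorphism. Again by formal smoothness, the composite $\Gamma\to D_1\to D$ lifts to $D_2$. Moreover $\overline t_1=w\overline t_2$ for some $w\in D$. If $\widetilde w\in D_2$ lifts $w$, then $(\widetilde wt_2)^a=0$. So $t_1\mapsto\widetilde wt_2$ extends the lifting of $\Gamma$ to a homomorphism $D_1\to D_2$. It reduces to the identity of $D$, so it is an isomorphism. This proves the claim.

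With only two charts there is no cocycle condition, so $\mathfrak U_1$ and $\mathfrak U_2$ glue to a flat formal lifting of $Y$. An ample line bundle lifts to it because $\HH^2(Y,\OO_Y)=0$. Grothendieck's existence theorem \cite[Thm.~5.4.5]{EGA3} then algebraises it to a flat projective $W$-scheme. It follows that $p$ is not nilpotent near any point of $\CL_2$, so the singularity type of $\Spec\BF_p$ does not occur.
\end{proof}

Theorem \ref{thm:A} follows from Theorem \ref{thm:murphy}, Corollary \ref{cor:nonliftable} and Theorem \ref{thm:planar}.

\begin{remark}
The obstruction to Murphy's law in Theorem \ref{thm:planar} is arithmetic. We do not determine which singularities of characteristic $0$ occur on $\CL_2$, and we do not claim that $20$ is the least multiplicity for which Theorem \ref{thm:B} holds.
\end{remark}

\end{document}
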